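\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-localization on typical hyperbolic surfaces]
{Non-localization of eigenfunctions at polynomial scales\\ on typical hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eigenfunctions, hyperbolic surfaces, Ehrenfest time, Teichm\"uller space}
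\subjclass[2020]{Primary 58J51; Secondary 35P20, 32G15, 42B37}

\begin{abstract}
We prove that on a Weil--Petersson random hyperbolic surface of large genus $g$, with probability close to one, no eigenfunction of high frequency $\la$ puts more than $\eps$ of its mass on a set of area $\la^{-\eps}$. The surface stays fixed as $\la\to\infty$, no eigenfunctions are discarded, and $\eps$ tends to zero as $g$ grows. It follows that $\|e_\la\|_{L^1}\ge\la^{-\eps}$. It also follows that, off a set carrying $\eps$ of the mass, the $L^2$-norms over balls of every radius $r$ are at most $\la^{\eps}r$, as opposed to the trivial $O(r^{1/2})$. In addition we obtain B\'erard's sup-norm bound with constant $\eps$. These results hold for almost every surface with few short loops. They come from square-root cancellation in sums over geodesics whose length is a large multiple of the Ehrenfest time, which we obtain by averaging over Teichm\"uller space.
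\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\HH$ be a compact oriented hyperbolic surface. We shall study the eigenfunctions
\begin{equation}\label{1.1}
-\Delta e_\la=(\tfrac14+\la^2)e_\la,\qquad \int_M|e_\la|^2\,dV=1,
\end{equation}
as $\la\to\infty$. Call $M$ \emph{$R$-sparse} if
\begin{equation}\label{1.2}
\#\{\gamma\in\Gamma:\ d(z,\gamma z)\le R\}\le R^2\quad\text{for all }z\in\HH .
\end{equation}
This holds if the systole of $M$ exceeds $R\ge1$, and it holds for most surfaces of large genus. In each genus the $R$-sparse surfaces form an open subset of Teichm\"uller space, and ``almost every'' refers to Lebesgue measure there.

Our main result is that, on almost all of these surfaces, sets of polynomially small area carry little of the mass of any eigenfunction.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $0<\eps<\frac12$ and $R\ge C_0\eps^{-40}$. Then for almost every $R$-sparse surface $M$ there is a $\la_0$ such that all eigenfunctions \eqref{1.1} with $\la\ge\la_0$ satisfy
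\begin{equation}\label{1.3}
\int_E|e_\la|^2\,dV\le\eps\quad\text{for every measurable }E\subset M\text{ with }|E|\le\la^{-\eps},
\end{equation}
as well as
\begin{equation}\label{1.4}
\|e_\la\|_{L^\infty(M)}\le\eps\,\la^{\frac12}/(\log\la)^{\frac12}.
\end{equation}
\end{theorem}

On any compact surface one has Sogge's $L^p$-bounds \cite{S88}, and also
\begin{equation}\label{1.5}
\|e_\la\|_{L^2(B_r(x))}\le Cr^{\frac12}\quad(\la^{-1}\le r\le \operatorname{Inj}M),
\qquad \|e_\la\|_{L^1(M)}\ge c\la^{-\frac14}.
\end{equation}
See \cite{S16} and \cite{SZ}. All of these are sharp on the sphere. Sogge \cite{S16} showed that a gain in the first bound of \eqref{1.5} gives a gain in the critical $L^p$-norm, and he asked when such a gain is possible. In negative curvature much more is expected. Sarnak \cite{Sa} conjectured that $\|e_\la\|_\infty=O(\la^\eps)$ for every $\eps>0$, which would replace the right sides of \eqref{1.5} by $\la^\eps r$ and $\la^{-\eps}$.

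The known gains in negative curvature are logarithmic. This is the case for B\'erard's bound $\|e_\la\|_\infty\le C(\la/\log\la)^{1/2}$ \cite{Be}, for the $L^p$ and $L^1$-bounds of Blair and Sogge \cite{BS18,BS19} and of Huang and Sogge \cite{HS}, and for the scales at which Han \cite{H} and Hezari and Rivi\`ere \cite{HR} prove equidistribution of a density one subsequence. Han asked whether polynomial scales can be reached. Power gains are known for Hecke eigenfunctions on arithmetic surfaces (see, e.g., \cite{IS,HH}), and they have been studied for random pseudodifferential perturbations that change with $\la$ \cite{IV}. For random hyperbolic surfaces, the gains in \cite{GLST,KT} are in terms of the genus, not the frequency.

The logarithms arise because one controls the wave group only up to the Ehrenfest time, which is of size $\log\la$. Information of this kind also underlies the theorems on semiclassical measures in \cite{An,AN,DJ}. It should not be expected to give \eqref{1.3}, since it is equally available for quantum cat maps, whose eigenfunctions can put half of their mass on one periodic orbit \cite{FND}. We shall use times $K\log\la$ with $K$ large.

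Here are the consequences for the quantities in \eqref{1.5}.

\begin{corollary}\label{cor1}
Let $\eps$ and $R$ be as in Theorem~\ref{main}. On almost every $R$-sparse surface, all eigenfunctions with $\la$ large satisfy
\begin{equation}\label{1.6}
\|e_\la\|_{L^1(M)}\ge\la^{-\eps}.
\end{equation}
Moreover, there is a set $G\subset M$, depending on $e_\la$, with $\int_G|e_\la|^2\,dV\ge1-\eps$ and
\begin{equation}\label{1.7}
|e_\la(x)|\le\la^{\eps},\qquad \|e_\la\|_{L^2(B_r(x))}\le\la^{\eps}r,
\qquad x\in G,\quad 0<r\le\operatorname{Inj}M .
\end{equation}
\end{corollary}

Indeed, the set where $|e_\la|>\la^{\eps/2}$ has area at most $\la^{-\eps}$. So \eqref{1.3} gives $1-\eps\le\la^{\eps/2}\|e_\la\|_{L^1}$, and \eqref{1.6} follows. By the Hardy--Littlewood maximal inequality, the set where \eqref{1.7} fails has area $O(\la^{-2\eps})$, so \eqref{1.3} applies to it as well.

\begin{corollary}\label{cor2}
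With probability tending to one as $g\to\infty$, a Weil--Petersson random surface of genus $g$ satisfies \eqref{1.3}, \eqref{1.4}, \eqref{1.6} and \eqref{1.7} for all $\la\ge\la_0(M)$, with $\eps=C(\log g)^{-1/40}$ and $C$ absolute.
\end{corollary}

For this, take $R=\frac14\log g$. Monk and Thomas \cite{MT} showed that, with probability tending to one, the set in \eqref{1.2} lies in a cyclic group for every $z$. It then has at most $1+2R/\operatorname{sys}M$ elements. By Mirzakhani \cite{Mi}, the probability that $\operatorname{sys}M<3/R$ tends to zero. Hence $M$ is $R$-sparse with probability tending to one.

Note that $\eps$ is limited by the geometry of $M$, and we cannot let it tend to zero on one surface. Thus we prove neither Sarnak's conjecture nor the equidistribution that Han asked for. We return to this in \S6.

Let us describe the proof and its sources. In \S2 we show that any $r^{-1}\la^{-6\delta}$ geodesic tubes of width $r$ in phase space carry little mass, where $\delta$ is a small multiple of $\eps$. As in Anantharaman \cite{An} and Brooks and Lindenstrauss \cite{BL}, this is done by playing the size of a set against a bound for a propagator. What remains of $e_\la$ is then small in $L^4$, by the argument of Fefferman \cite{Fe} and C\'ordoba \cite{Co}, which Blair and Sogge \cite{BS15} adapted to eigenfunctions. The bound for the propagator is proved in \S3. A majorant principle, familiar from Dirichlet polynomials \cite{Mo}, turns it into a problem of counting geodesics whose length functions have nearly the same differential. This leads to matrices resembling the transfer operators of Tsujii \cite{Ts} and of Faure and Weich \cite{FW}. The main geometric input is in \S4: on a sparse surface, a bounded number of points of $\partial\HH$ can be moved almost independently by deforming the surface. We prove \eqref{1.4} in \S5.

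\section{Proof of the non-localization estimate}

Teichm\"uller space is covered by countably many charts $\om\in\R^{6g-6}$ in which the groups are $F_\om\Gamma F_\om^{-1}$, for quasiconformal maps $F_\om$ of $\HH$ depending analytically on $\om$ (see \cite{Ah}). Write $\gamma_\om=F_\om\gamma F_\om^{-1}$, and let $M_\om$ be the quotient surface. It suffices to treat almost every $\om$ in a closed ball $\Omega$, a neighborhood of which consists of $R$-sparse surfaces. Fix a compact set $\mathcal F\subset\HH$ that contains $o=i$ and a fundamental domain for each of them.

Constants $C$ may depend on $\Omega$, $R$ and the other fixed parameters. Constants $C_*$ are absolute, and only these enter the conditions on $R$. A quantity is \emph{negligible} if it is $O(\la^{-q})$ for every $q$.

If $z,z'$ lie in a fixed compact set and $1\le d(z,\gamma_\om z')\le T$, then, viewing $\gamma_\om$ in $SL_2(\R)$,
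\begin{equation}\label{2.1}
\|\partial_\om^\beta\gamma_\om\|\le C_\beta T^{|\beta|}\|\gamma_\om\|,\qquad
|\partial_\om^\beta\partial_{z,z'}^{\beta'}d(z,\gamma_\om z')|\le C_{\beta\beta'}T^{|\beta|}\quad(|\beta|+|\beta'|\ge1).
\end{equation}
To see this, follow the geodesic from $z$ to $\gamma_\om z'$ in unit steps. This writes $\gamma$ as a product of $O(T)$ elements of a fixed finite set, in such a way that a product of $j$ consecutive factors has norm $\approx e^{j/2}$. Leibniz's rule gives the first bound. The second follows because $2\cosh d(z,\gamma_\om z')=\|h_z^{-1}\gamma_\om h_{z'}\|_{HS}^2$ if $h_zo=z$ and $h_{z'}o=z'$.

Let $e^{-T/4}\le r\le1$. A \emph{$(T,r)$-family at $\om_0$} is a set $X\subset\Gamma$, together with points $z,z'\in\mathcal F$, such that the following holds at $\om=\om_0$. The lengths
$$d_\gamma(\om)=d(z,\gamma_\om z'),\qquad\gamma\in X,$$
are $T+O(1)$, the directions from $z$ to the points $\gamma_\om z'$ lie in an arc of length $O(r)$, and so do the directions from $z'$ to the points $\gamma_\om^{-1}z$. Such a family has $O(r^2e^T)$ elements. Let $\Omega_0$ be the ball of radius $\la^{-3/4}$ about $\om_0\in\Omega$. The key estimate is the following one, whose proof we defer to \S3.

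\begin{proposition}\label{mean}
Let $0<\delta\le\frac18$, $k,K\ge1$ and $R\ge C_*(kK/\delta)^4$. For $1\le i\le k$ let $X_i$ be a $(T_i,r)$-family at $\om_0$, with $\delta\log\la\le T_i\le K\log\la$. For $\gamma=(\gamma_i)\in\prod X_i$, suppose that $|\partial_\om^\beta a_\gamma|\le C_\beta A\la^{(1-\delta)|\beta|}$ on the double of $\Omega_0$, for all $\beta$. Then
\begin{equation}\label{2.2}
\frac1{|\Omega_0|}\int_{\Omega_0}\Bigl|\sum_\gamma a_\gamma(\om)\,e^{i\la\sum_id_{\gamma_i}(\om)}\Bigr|^2d\om
\le CA^2\prod_{i=1}^k\bigl(r^2e^{T_i}\la^\delta\bigr).
\end{equation}
\end{proposition}

We now deduce \eqref{1.3}. Choose $\delta\in[\eps/50,\eps/25]$ with $1/(2\delta)\in\N$, and put
$$J=\lceil28\delta^{-2}\eps^{-2}\rceil,\qquad\theta=\la^{-\frac12+\delta}.$$
From now on $\la$ runs through the square roots of the positive integers, and $e$ denotes any normalized eigenfunction with frequency in $[\la,\la+\la^{-1}]$. These intervals cover all large frequencies. For each $\la$ we cover $\Omega$ by balls $\Omega_0$ with bounded overlap.

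\subsection*{Kernels}
Let $P=\sqrt{-\Delta-1/4}$. Functions of $P-\la$ are taken to vanish on the eigenspaces of $-\Delta$ below $1/4$. If $\psi\in C_0^\infty(\R)$ and $0\le T\le C\log\la$, then $\hat\psi(P-\la)e^{-iT(P-\la)}$ differs negligibly in norm from $\hat\Theta(P)$, where
$$\Theta(u)=e^{i\la u}\psi(u-T)+e^{-i\la u}\psi(-u-T).$$
For any even $\Theta\in C_0^\infty$, the kernel of $\hat\Theta(P)$ on $M_\om$ is $\sum_\gamma\mathsf k(d(z,\gamma_\om z'))$, where
\begin{equation}\label{2.3}
\mathsf k(d)=\frac{-1}{\sqrt2\,\pi}\int_d^\infty\frac{\Theta'(u)\,du}{\sqrt{\cosh u-\cosh d}}
=\frac1{2\pi}\int_0^\infty\hat\Theta(s)\varphi_s(d)\,s\tanh(\pi s)\,ds
\end{equation}
and $\varphi_s$ is the spherical function (see \cite{Iw}). In our case $\mathsf k(d)=0$ for $d\ge T+C$. If $T$ is large, the substitution $u=d+v$ shows that, up to a negligible error,
\begin{equation}\label{2.4}
\mathsf k(d)=\la^{\frac12}e^{-T/2}e^{i\la d}a(d),
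\end{equation}
where $a$ is supported in $|d-T|\le C$ and is bounded with all its derivatives.

Fix an even $\psi\ge0$ supported in $(-1,1)$ with integral one, and let $\rho=\hat\psi$. The operators
$$\rho(P-\la)\qquad\text{and}\qquad U=\rho(P-\la)\,e^{-2i(\log\la)(P-\la)}$$
are normal contractions, and both multiply $e$ by $1+o(1)$. Formula \eqref{2.4} applies to $U^j$, $1\le j\le J$, with $T=2j\log\la$.

\subsection*{Wave packets}
Choose points $z_\nu\in\mathcal F$ that project to a maximal $\la^{-1/2}$-separated subset of $M_{\om_0}$. Choose $\chi_\nu\in C_0^\infty(\HH)$ supported within $2\la^{-1/2}$ of $z_\nu$, with $|\partial^\beta\chi_\nu|\le C_\beta\la^{|\beta|/2}$, such that $\sum\chi_\nu^2=1$ on $M_{\om_0}$. In normal coordinates $x$ about $z_\nu$, in which $dV=\mathcal J\,dx$, put
$$\phi_\tau=(2\pi)^{-1}\la^{\frac12}\chi_\nu\,\mathcal J^{-\frac12}e^{ix\cdot\zeta},\qquad\tau=(\nu,\zeta),\quad\zeta\in\la^{\frac12}\Z^2 .$$
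We write $z_\tau=z_\nu$ and $\zeta_\tau=\zeta$. If $\Psi$ is real and $\nabla\Psi$ and $a$ are bounded in $C^\infty$, then rescaling and integrating by parts gives
\begin{equation}\label{2.5}
\Bigl|\int e^{i\la\Psi}a\,\phi_\tau\,dV\Bigr|\le C_q\la^{-\frac12}\bigl(1+\la^{-\frac12}|\la\nabla\Psi(z_\tau)+\zeta_\tau|\bigr)^{-q}.
\end{equation}

We use the same $\phi_\tau$, projected to $M_\om$, for every $\om\in\Omega_0$. By Parseval's formula, $\sum_\tau\phi_\tau\otimes\phi_\tau^*$ is multiplication by $\sum\chi_\nu^2$, and this function is $1+O(\la^{-1/4})$ on $M_\om$. So, with $c_\tau=\langle e,\phi_\tau\rangle$,
\begin{equation}\label{2.6}
\sum_\tau|c_\tau|^2=1+o(1),\qquad\Bigl\|e-\rho(P-\la)\sum_\tau c_\tau\phi_\tau\Bigr\|_{L^2}=o(1).
\end{equation}
Apply the Euclidean operator $\Delta_x+\la^2$ to $\chi_\nu\mathcal J^{1/2}e$ and sum the squared norms over $\nu$. Since the metric is Euclidean up to $O(|x|^2)$ and $\|\nabla^je\|_{L^2}\le C\la^j$, we get $\sum(|\zeta_\tau|^2-\la^2)^2|c_\tau|^2\le C\la^3$. Hence \eqref{2.6} remains true if we keep only the $\tau$ with $\bigl||\zeta_\tau|-\la\bigr|\le\la\theta$, as we do from now on. There are fewer than $\la^2$ of these \emph{packets}.

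Let $\ell_\tau\in\partial\HH\times\partial\HH$ be the oriented geodesic through $z_\tau$ in the direction $\zeta_\tau$. We measure distances in $\partial\HH$ by identifying it with the unit circle, as seen from $o$. For each of the scales
\begin{equation}\label{2.7}
r=\la^{-j\delta},\qquad2\le j\le\tfrac1{2\delta}-1,
\end{equation}
partition $\partial\HH\times\partial\HH$ into squares of side $\approx r$. Split the packets with $\ell_\tau$ in a given square into $O(1/r)$ \emph{cells} $Q$, in each of which the base points and directions vary by $O(r)$. The \emph{mass} of a set of packets is the sum of $|c_\tau|^2$ over it. A square is \emph{heavy} if its packets have mass greater than $r\la^{6\delta}$.

\begin{lemma}\label{heavy}
For almost every $\om\in\Omega$ the following holds if $\la$ is large. For every $e$ and each scale \eqref{2.7}, the heavy squares have total mass at most $13/(\delta J)$.
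\end{lemma}

\begin{proof}
Put $B_Q=\sum_{\tau\in Q}\phi_\tau\otimes\phi_\tau^*$. Given $1\le k,j_1,\dots,j_k\le J$, packets $\tau_0,\tau_k$, and cells $Q_1,\dots,Q_{k-1}$ at scale $r$, let
\begin{align*}
S(\om)&=\bigl\langle U^{j_1}B_{Q_1}U^{j_2}\cdots B_{Q_{k-1}}U^{j_k}\phi_{\tau_k},\phi_{\tau_0}\bigr\rangle\\
&=\sum_{\tau_1\in Q_1,\dots,\tau_{k-1}\in Q_{k-1}}\ \prod_{i=1}^k\langle U^{j_i}\phi_{\tau_i},\phi_{\tau_{i-1}}\rangle .
\end{align*}
We first show that for almost every $\om$, all large $\la$, and all such data,
\begin{equation}\label{2.8}
|S(\om)|\le(r^2\la^{5\delta})^k.
\end{equation}

Let $Q_0=\{\tau_0\}$, $Q_k=\{\tau_k\}$ and $T_i=2j_i\log\la$, and let $w_i$ be the base point of some packet of $Q_i$. By \eqref{2.4}, up to negligible errors the $i$th factor is the sum over $\gamma_i\in\Gamma$ of
\begin{equation}\label{2.9}
\la^{\frac12}e^{-T_i/2}\iint e^{i\la d}a(d)\,\overline{\phi_{\tau_{i-1}}(z)}\,\phi_{\tau_i}(z')\,dV(z)\,dV(z'),\qquad d=d(z,\gamma_{i,\om}z').
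\end{equation}
This is $O(\la^{-1/2}e^{-T_i/2})$. By \eqref{2.5} it is negligible unless, up to angles $O(\theta)$, the vector $\zeta_{\tau_{i-1}}$ points away from $\gamma_iw_i$ and $\zeta_{\tau_i}$ points towards $\gamma_i^{-1}w_{i-1}$. Here we used that moving the far endpoint by $O(1)$ changes a direction by $O(e^{-T_i})$. By \eqref{2.1} we may impose these conditions at $\om=\om_0$, and we discard the other terms.

Since $\theta\le r$, each $\gamma_i$ now ranges over a $(T_i,r)$-family with base points $w_{i-1},w_i$. Suppose that all the $\gamma_i$ are given, and let $0<i<k$. The directions from $z_{\tau_i}$ to $\gamma_i^{-1}w_{i-1}$ and to $\gamma_{i+1}w_{i+1}$ are opposite up to $O(\theta)$. So $z_{\tau_i}$ is within $O(\theta)$ of the geodesic joining these two points. It is also within $O(r)$ of $w_i$. This leaves $O(r\theta\la)$ base points, and $O(\la^{2\delta})$ vectors $\zeta_{\tau_i}$ for each, and so $O(r\la^{1/2+3\delta})$ packets $\tau_i$.

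Summing over the packets, we can write $S$ as in \eqref{2.2}, up to a negligible error, with
$$|a_\gamma|\le C\la^{-\frac k2}\bigl(r\la^{\frac12+3\delta}\bigr)^{k-1}\prod e^{-T_i/2}\le CA,\qquad A=(r\la^{3\delta})^k\prod e^{-T_i/2}.$$
In \eqref{2.9} we have $|\partial_\om^\beta(d-d_{\gamma_i})|\le Cr(\log\la)^{|\beta|}$, by \eqref{2.1}. As $r\le\la^{-2\delta}$, each $\om$-derivative of $a_\gamma$ costs at most $C\la^{1-\delta}$.

Let $p=3/\delta$, and apply Proposition~\ref{mean} to the $p$th power of this sum. There are at most $pJ$ families, and $K=2J$, so the hypothesis $R\ge C_0\eps^{-40}$ suffices. We find that the mean of $|S|^{2p}$ over $\Omega_0$ is at most $C(r^4\la^{7\delta})^{kp}$. Thus \eqref{2.8} fails on a fraction $O(\la^{-9k})$ of $\Omega_0$. For each $k$ there are $O(\la^{2k+2})$ choices of the data. So the set of $\om\in\Omega$ for which some instance of \eqref{2.8} fails has measure $O(\la^{-5})$. This is summable over $\la^2\in\N$, and the Borel--Cantelli lemma gives our claim.

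Now fix such an $\om$, an eigenfunction $e$ and a scale $r$. The heavy squares contain $O(r^{-2}\la^{-6\delta})$ cells. Let $B$ be one half of the sum of the corresponding $B_Q$, so that $0\le B\le I$. By \eqref{2.8},
\begin{equation}\label{2.10}
\|BU^{j_1}B\cdots U^{j_k}B\|\le C\la^4(r^{-2}\la^{-6\delta})^{k-1}(r^2\la^{5\delta})^k\le C\la^{5-\delta k}.
\end{equation}
The polynomial
$$f(t)=\bigl\langle\bigl(U(I+(t-1)B)\bigr)^Je,e\bigr\rangle$$
is bounded by one on the unit disc, and $f'(1)=J\langle Be,e\rangle+o(1)$. By \eqref{2.10}, the coefficient of $(t-1)^{k+1}$ is $o(1)$ when $k\ge6/\delta$. So $f$ is within $o(1)$ of a polynomial of degree at most $6/\delta$. Bernstein's inequality gives $J\langle Be,e\rangle\le6/\delta+o(1)$, uniformly in $e$. The heavy squares have mass $2\langle Be,e\rangle$, and so the lemma follows.
\end{proof}

Let $\mathcal G$ be the set of packets that lie in no heavy square at any scale. Rounding a radius up to the next scale in \eqref{2.7}, or using \eqref{2.6} if it exceeds $\la^{-2\delta}$, we obtain for every $\ell\in\partial\HH\times\partial\HH$
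\begin{equation}\label{2.11}
\sum_{\tau\in\mathcal G,\ |\ell_\tau-\ell|\le r}|c_\tau|^2\le Cr\la^{8\delta},\qquad r\ge\theta .
\end{equation}

\begin{lemma}\label{L4}
The function $e'=\rho(P-\la)\sum_{\tau\in\mathcal G}c_\tau\phi_\tau$ satisfies $\|e'\|_{L^4(M_\om)}\le C\la^{6\delta}$.
\end{lemma}

\begin{proof}
Up to a negligible smoothing operator, $\rho(P-\la)$ has a kernel \eqref{2.3} that vanishes for $d\ge1$. So we may work on a fixed compact subset of $\HH$. Let $0\le\chi\in C_0^\infty(\HH)$ equal one there. In terms of the Poisson kernel $\mathcal P$, we have
$$\varphi_s(d(z,z'))=\frac1{2\pi}\int_{\partial\HH}\mathcal P(z,b)^{\frac12+is}\mathcal P(z',b)^{\frac12-is}\,db .$$
By the second formula in \eqref{2.3} and Minkowski's inequality, it suffices to show that $\int\chi|\sum_{\mathcal G}c_\tau u_\tau|^4\le C\la^{24\delta}$ for each $s$ with $|s-\la|\le\la^\delta$, where
$$u_\tau(z)=\la\iint\mathcal P(z,b)^{\frac12+is}\mathcal P(z',b)^{\frac12-is}\phi_\tau(z')\,dV(z')\,db .$$

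Let $b_\tau$ be the forward endpoint of $\ell_\tau$. By \eqref{2.5} we may insert a smooth cutoff to $|b-b_\tau|\le C\theta$. This shows that $|u_\tau|\le C\la^\delta$. The $b$-derivative of $\log(\mathcal P(z,b)/\mathcal P(z',b))$ is comparable in size to the distance from $z$ to the geodesic through $z'$ and $b$. Since $\la\theta^2=\la^{2\delta}$, integration by parts in $b$ shows that $u_\tau$ is negligible on $\operatorname{supp}\chi$ off the tube $\mathcal T_\tau$ of points of $\operatorname{supp}\chi$ within $C\theta$ of $\ell_\tau$.

By the triangle inequality we may assume that all the $b_\tau$ lie in one short arc. Choose a half-plane model in which this arc is a short interval about $0$. Divide it into intervals $I$ of length $\theta$, and let $u_I=\sum_{\tau\in\mathcal G,\,b_\tau\in I}c_\tau u_\tau$. In $\int\chi u_{I_1}u_{I_2}\overline{u_{I_3}u_{I_4}}$, the phase of the $z$-integral is $-2s\log|p_1(z)/p_2(z)|$, where
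$$p_1=(z-b_1)(z-b_2),\qquad p_2=(z-b_3)(z-b_4).$$
Write $p_1-p_2=\alpha z+\beta$, with $\alpha,\beta\in\R$. All derivatives of the phase are $O(\la(|\alpha|+|\beta|))$. Its gradient is comparable to $\la|\alpha p_2-(\alpha z+\beta)p_2'|$. When $p_2=z^2$ this equals $\la|z(\alpha z+2\beta)|\ge c\la(|\alpha|+|\beta|)$, and the same lower bound persists if the arc is short. So the integral is negligible unless $|\alpha|+|\beta|\le\theta^2$, in which case the roots of $p_1$ and $p_2$ match up to $O(\theta)$. Therefore
$$\int\chi\Bigl|\sum_Iu_I\Bigr|^4\le C\int\chi\Bigl(\sum_I|u_I|^2\Bigr)^2+O(1).$$

Given $z$ and $I$, there are $O(\la^{1/2+3\delta})$ packets with $b_\tau\in I$ and $z\in\mathcal T_\tau$. By the Cauchy--Schwarz inequality, up to a negligible error,
$$\sum_I|u_I|^2\le C\la^{\frac12+5\delta}\sum_{\tau\in\mathcal G}|c_\tau|^2\mathbf 1_{\mathcal T_\tau}.$$
Two of our tubes meet in area $O(\theta^2/(\theta+|\ell_\tau-\ell_{\tau'}|))$, as one sees in the Klein model. Summing dyadically and using \eqref{2.11}, we bound the last integral by $C\la^{1+10\delta}\theta^2\la^{8\delta}\log\la\le C\la^{24\delta}$.
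\end{proof}

We can now prove \eqref{1.3}. There are fewer than $1/(2\delta)$ scales. So by Lemma~\ref{heavy} the packets outside $\mathcal G$ have mass at most $7/(\delta^2J)\le\eps^2/4$, and by \eqref{2.6} we get $\|e-e'\|_{L^2}\le\eps/2+o(1)$. If $|E|\le\la^{-\eps}$, then H\"older's inequality and Lemma~\ref{L4} give
$$\|e\|_{L^2(E)}\le C\la^{-\frac\eps4+6\delta}+\tfrac\eps2+o(1).$$
Since $6\delta<\eps/4$, this is less than $\eps$ for large $\la$.

\section{Proof of the mean value estimate}

In this section $\nabla$ is the gradient in $\om$ at $\om_0$, and $\Gamma$ acts through $\gamma_{\om_0}$. All bounds are uniform in $\om_0\in\Omega$. A \emph{Gaussian vector of size $\Sigma$} is a random $\xi\in\R^{6g-6}$ with
\begin{equation}\label{3.1}
\E\,e^{i\xi\cdot v}=e^{-\Sigma^2|v|^2/2}.
\end{equation}
We shall repeatedly use the fact that the right side is positive.

\begin{proposition}\label{moment}
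Let $0<\kappa<1$, $k\in\N$ and $R\ge C_*(k/\kappa)^4$. If $X$ is a $(T,r)$-family at $\om_0$ and $\xi$ is a Gaussian vector of size at least $e^{\kappa T}$, then
\begin{equation}\label{3.2}
\E\Bigl|\sum_{\gamma\in X}e^{i\xi\cdot\nabla d_\gamma}\Bigr|^{2k}\le C\bigl(r^2e^{(1+\kappa)T}\bigr)^k .
\end{equation}
\end{proposition}

Let us first see that this implies Proposition~\ref{mean}. Majorize $\mathbf 1_{\Omega_0}$ by a bump function on the doubled ball, and expand the square in \eqref{2.2}. The phases are $\la D$, where $D=\sum(d_{\gamma_i}-d_{\gamma_i'})$. Suppose that $|\nabla D|>\la^{-\delta/2}$. By \eqref{2.1}, the gradient is at least half as large throughout the doubled ball, and each integration by parts gains $\la^{-\delta/2}$. There are only polynomially many terms, so together these contribute $O(A^2)$. Each of the other terms is $O(A^2)$. If $\xi$ has size $\la^{\delta/2}$, then by \eqref{3.1} their number is at most
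$$2\,\E\prod_{i=1}^k\Bigl|\sum_{\gamma\in X_i}e^{i\xi\cdot\nabla d_\gamma}\Bigr|^2 .$$
H\"older's inequality and \eqref{3.2} with $\kappa=\delta/(2K)$ now give \eqref{2.2}.

To prove \eqref{3.2} we shall cut each geodesic into pieces, and write the sum as a product of matrices. A point $x\in\partial\HH$ moves under deformation as $x(\om)=F_\om F_{\om_0}^{-1}(x)$. This \emph{boundary motion} has bounded velocity, and it is equivariant: $(\gamma x)(\om)=\gamma_\om(x(\om))$. For $x\ne y$, using the chordal distance, let
$$\Phi(x,y)=2\nabla\log|x(\om)-y(\om)|.$$

\begin{proposition}\label{matrix}
Let $0<\eta<\frac1{10}$, $p\ge1$ and $R\ge C_*(p/\eta)^2$. Fix two disjoint closed arcs of $\partial\HH$. Let $x$ and $y$ range over finite families of points in the first and second arc respectively, each with $O(1)$ members in any arc of length $1/N$. If $\xi$ is a Gaussian vector of size $N^{1-\eta}$, then the matrix $\cM=(e^{i\xi\cdot\Phi(x,y)})_{x,y}$ satisfies
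\begin{equation}\label{3.3}
\bigl(\E\|\cM\|_{\ell^2\to\ell^2}^p\bigr)^{1/p}\le CN^{\frac12+5\eta}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{moment}]
We may assume that $T$ is large. Put $l=\lceil12/\kappa\rceil$, $n=T/l$, $N=e^n$ and $\eta=\kappa/20$. Write each $\gamma\in X$ as $\alpha_1\cdots\alpha_l$, where $\alpha_1\cdots\alpha_jo$ is within $O(1)$ of the point at distance $jn$ from $z$ on the ray through $\gamma z'$. Let $\mathcal A_j$ be the set of values taken by $\alpha_j$. Then $|\mathcal A_j|\le CN$. Geodesics whose initial directions differ by $O(r)$ stay within $O(1)$ of each other up to time $\log(1/r)$. Applying this at both ends, we get
\begin{equation}\label{3.4}
|\mathcal A_j|\le C\quad\text{if }\ jn\le\log(1/r)\ \text{ or }\ (j-1)n\ge T-\log(1/r).
\end{equation}

Let $\mathsf g_j=\alpha_{j,\om}$, except that $\mathsf g_1=h_z^{-1}\alpha_{1,\om}$ and $\mathsf g_l=\alpha_{l,\om}h_{z'}$. Let $x_j$ and $y_j$ be the endpoints of the rays from $o$ through $\mathsf g_jo$ and $\mathsf g_j^{-1}o$, at $\om=\om_0$. As $\alpha_j$ runs through $\mathcal A_j$, each of these falls $O(1)$ times in any arc of length $1/N$. The points $\mathsf g_j^{-1}o$ and $\mathsf g_{j+1}o$ are at distance $n+O(1)$ from $o$ and $2n+O(1)$ from each other, and so $|y_j-x_{j+1}|\ge c>0$. We claim that there are functions $\Lambda_j$ on $\mathcal A_j$ such that
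\begin{equation}\label{3.5}
\nabla d_\gamma=\sum_{j=1}^l\Lambda_j(\alpha_j)+\sum_{j=1}^{l-1}\Phi(y_j,x_{j+1})+O(T/N).
\end{equation}

This is a differentiated form of the avalanche principle of \cite{GS}. To prove it, use the singular value decomposition
$$\mathsf g_j=s_j\bigl(u_jv_j^t+s_j^{-2}u_j^\perp(v_j^\perp)^t\bigr),\qquad s_j^2\approx N .$$
By \eqref{2.1}, the gradients of $\log s_j$, $u_j$ and $v_j$ are $O(T)$. Identify $\partial\HH$ with the projective line. At $\om_0$ we then have $x_j=[u_j]$, $y_j=[v_j^\perp]$ and $2|v_j\cdot u_{j+1}|=|y_j-x_{j+1}|$. Multiplying out,
$$2\cosh d_\gamma=\|\mathsf g_1\cdots\mathsf g_l\|_{HS}^2=\prod_js_j^2\cdot\Bigl(\prod_{j<l}(v_j\cdot u_{j+1})^2+\mathcal R\Bigr),$$
where $\mathcal R$ and $\nabla\mathcal R$ are $O(T/N)$. Taking logarithmic derivatives gives \eqref{3.5}, with $\Lambda_j=2\nabla\log s_j$, provided that $[u_j]$ for $j>1$ and $[v_j^\perp]$ for $j<l$ have the velocity of the boundary motion up to $O(T/N)$. For $1<j<l$, let $q(\om)$ be the boundary motion of the point $[v_j(\om_0)]$. By equivariance, $\mathsf g_jq(\om)$ is the boundary motion of $x_j$. The tangent of its angle with $[u_j]$ is $s_j^{-2}$ times the tangent of the angle between $q(\om)$ and $[v_j]$, and so it has gradient $O(T/N)$. For $j=l$ we argue in the same way, letting $h_{z'}q(\om)$ follow the boundary motion. The argument applied to $\mathsf g_j^{-1}$ handles $[v_j^\perp]$. This proves \eqref{3.5}.

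By \eqref{3.1}, and since $N\le e^{\kappa T/2}$, the left side of \eqref{3.2} is at most $O(1)$ plus the number of $2k$-tuples with
$$\Bigl|\sum_{i=1}^k(\nabla d_{\gamma_i}-\nabla d_{\gamma_i'})\Bigr|\le1/N .$$
Let $\Lambda(\alpha)$ be the sum of the main terms in \eqref{3.5}, and let $\xi'$ be a Gaussian vector of size $N^{1-\eta}$. By \eqref{3.1} and \eqref{3.5}, this number is at most $C\,\E|\sum_\alpha e^{i\xi'\cdot\Lambda(\alpha)}|^{2k}$. That expectation can only grow if we enlarge the set of sequences $\alpha$. Partition $\partial\HH$ into equal arcs of length less than $c/3$, and allow every $\alpha\in\prod\mathcal A_j$ such that, for each $j$, the arcs containing $y_j$ and $x_{j+1}$ have disjoint closures. The factors $e^{i\xi'\cdot\Lambda_j}$ act as diagonal unitary matrices, and hence
$$\Bigl|\sum_\alpha e^{i\xi'\cdot\Lambda(\alpha)}\Bigr|\le|\mathcal A_1|^{\frac12}|\mathcal A_l|^{\frac12}\prod_{j<l}\|\cM_j\|,$$
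where each $\cM_j$ consists of boundedly many blocks as in Proposition~\ref{matrix}. By \eqref{3.4}, all but at most $3+(T-2\log(1/r))/n$ of the $\cM_j$ have bounded norm. To the others we apply H\"older's inequality and \eqref{3.3} with $p=2kl$. The $L^{2k}$-norm of the sum is thus at most
$$CN^3\,re^{T/2}e^{5\eta T}\le Cre^{(1+\kappa)T/2},$$
which is \eqref{3.2}.
\end{proof}

To prove Proposition~\ref{matrix} we need a formula for the boundary motion. Work in a half-plane model, and let $\mathcal B$ be the space of bounded $\Gamma$-invariant Beltrami coefficients, with the sup-norm. Each $\mu\in\mathcal B$ defines a tangent vector to Teichm\"uller space, whose length in our chart is $O(\|\mu\|_\infty)$. If the deformation is normalized to fix $0$, $1$ and $\infty$, the velocity of $x\in\R$ is
\begin{equation}\label{3.6}
V(x)[\mu]=-\frac2\pi\operatorname{Re}\iint_\HH\mu(\zeta)\Bigl(\frac1{\zeta-x}+\frac{x-1}{\zeta}-\frac x{\zeta-1}\Bigr)dA(\zeta),
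\end{equation}
where $dA$ is Euclidean area \cite[Chapters V and VI]{Ah}. We regard $V(x)$ as an element of the real dual space $\mathcal B^*$. The next lemma, which we prove in \S4, is the only place where sparseness is used.

\begin{lemma}\label{relations}
Let $\Gamma\backslash\HH$ be $R$-sparse, with $R\ge C_*$, and let $2m\le R$. Let $\sigma,\kappa_1,\dots,\kappa_{2m}>0$ and $A\ge1$, and let $I_i\subset\R$ be intervals of lengths $A\sigma/\kappa_i$. Consider the $x\in\prod I_i$ for which there are real $c_i$ with
\begin{equation}\label{3.7}
\Bigl\|\sum_{i=1}^{2m}c_iV(x_i)\Bigr\|_{\mathcal B^*}\le\sigma,\qquad\kappa_i\le|c_i|\le2\kappa_i .
\end{equation}
These $x$ can be covered by $C_RA^{m(1+C_*R^{-1}\log R)}$ boxes with sides $\sigma/\kappa_i$.
\end{lemma}

The exponent $m$ is what one gets when the terms of \eqref{3.7} cancel in pairs.

\begin{proof}[Proof of Proposition~\ref{matrix}]
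Let $m=\lceil p/\eta\rceil$ and $b=N^\eta$, with $N$ large. Choose a half-plane model in which the two arcs are bounded intervals. For subintervals $I$ and $J$ of these, let $\cM_{IJ}$ be the corresponding submatrix. By \eqref{3.1},
\begin{equation}\label{3.8}
\cN(I,J):=\E\tr(\cM_{IJ}\cM_{IJ}^*)^m=\sum e^{-(N/b)^2|\Psi|^2/2},
\end{equation}
where the sum is over all cycles $(x_1,y_1,\dots,x_m,y_m)$ with $x_i\in I$ and $y_i\in J$, indices are taken mod $m$, and
$$\Psi=\sum_i\bigl(\Phi(x_i,y_i)-\Phi(x_{i+1},y_i)\bigr).$$
Now $\Psi$ is the differential of the logarithm of a product of cross-ratios. It therefore depends neither on the model nor on the normalization of the deformation, and as an element of $\mathcal B^*$ it is
\begin{equation}\label{3.9}
\Psi=2\sum_i\Bigl(\frac{V(x_i)-V(y_i)}{x_i-y_i}-\frac{V(x_{i+1})-V(y_i)}{x_{i+1}-y_i}\Bigr),\qquad\|\Psi\|_{\mathcal B^*}\le C|\Psi| .
\end{equation}

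We only consider intervals with $|I||J|\ge b^3/N$. If also $|I||J|\le b^4/N$, then counting all cycles gives $\cN(I,J)\le C(b^4N)^m$.

Suppose that $|I||J|>b^4/N$. Call a cycle \emph{separated} if $|x_i-x_{i+1}|\ge|I|/(2b)$ and $|y_i-y_{i+1}|\ge|J|/(2b)$ for all $i$. In \eqref{3.9}, the coefficient of $V(y_i)$ has size $\approx|x_i-x_{i+1}|$ and that of $V(x_i)$ has size $\approx|y_{i-1}-y_i|$. For separated cycles there are $O((\log N)^{2m})$ choices for the dyadic sizes of these coefficients. The terms of \eqref{3.8} with $|\Psi|>b^2/N$ add up to $O(1)$. To the others we apply Lemma~\ref{relations}, with $\sigma=Cb^2/N$ and $A=N|I||J|$; its intervals are long enough to contain $I$ and $J$. The resulting boxes have sides $O(b^3/(N|J|))$ in the $x_i$ and $O(b^3/(N|I|))$ in the $y_i$. So each contains $O((b^6/(|I||J|))^m)$ cycles. Since $C_*R^{-1}\log R\le\eta$, the separated cycles contribute at most $CN^{m(1+8\eta)}$.

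We remove the other cycles by H\"older's inequality, as is done for degenerate cycles in graphs (compare \cite{Ja}). If $|x_1-x_2|<|I|/(2b)$, then $x_1$ and $x_2$ lie in the same interval $I'$ of one of two fixed partitions of $\R$ into intervals of length $|I|/b$. For either partition, let $\mathcal D$ be the block diagonal part of $\cM_{IJ}\cM_{IJ}^*$. The cycles with $x_1$ and $x_2$ in the same $I'$ contribute
$$\E\tr\bigl(\mathcal D\,(\cM_{IJ}\cM_{IJ}^*)^{m-1}\bigr)\le\Bigl(\sum_{I'}\cN(I'\cap I,J)\Bigr)^{\frac1m}\cN(I,J)^{1-\frac1m}.$$
The same applies to the other consecutive pairs, and to the $y_i$. All terms in \eqref{3.8} are positive, and so we conclude that
$$\cN(I,J)\le CN^{m(1+8\eta)}+Cb\max_{I'}\cN(I',J)+Cb\max_{J'}\cN(I,J'),$$
where $I'\subset I$ and $J'\subset J$ have lengths $|I|/b$ and $|J|/b$.

Start with the full intervals and iterate until $|I||J|\le b^4/N$. This takes at most $1/\eta$ steps, and the factors $b$ multiply to at most $N$. Hence $\E\|\cM\|^{2m}\le CN^{1+m(1+8\eta)}\le CN^{m(1+9\eta)}$, which implies \eqref{3.3}.
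\end{proof}

\section{Linear relations between boundary velocities}

We now prove Lemma~\ref{relations}. In this section all implied constants are absolute, and $R$ is large. Let $B=\lceil e^{R/100}\rceil$. It is enough to prove the following statement about a single step.

\emph{Suppose that $\kappa_i|I_i|=\sigma'\ge B\sigma$ for all $i$, and divide each $I_i$ into $B$ equal parts. Then at most $(R^{C_*}B)^m$ of the $B^{2m}$ resulting boxes contain a solution of \eqref{3.7}.}

Indeed, we can apply this $\lfloor\log A/\log B\rfloor$ times, and then subdivide once more at a cost of $B^{2m}$.

For $I=[s,s+t]$ and $x=s+ut\in I$, put $o_I=s+it$ and
$$D_I(x)=t^{-1}\bigl(V(x)-(1-u)V(s)-uV(s+t)\bigr).$$
By \eqref{3.6}, $D_I(x)[\mu]=-\frac2\pi\operatorname{Re}\iint\mu\,q_{I,x}\,dA$, where
$$q_{I,x}(\zeta)=\frac1t\Bigl(\frac1{\zeta-x}-\frac{1-u}{\zeta-s}-\frac u{\zeta-s-t}\Bigr).$$
We have, for $\varrho\ge0$ and $|x-x'|\le t/B$,
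\begin{equation}\label{4.1}
\iint_{d(\zeta,o_I)\ge\varrho}|q_{I,x}|\,dA\le C_*e^{-\varrho/2},\qquad
\iint|q_{I,x}-q_{I,x'}|\,dA\le C_*\frac{\log B}B .
\end{equation}
By scaling it suffices to check this for $I=[0,1]$. There $q_{I,x}$ has simple poles with bounded residues and is $O(|\zeta|^{-3})$ at infinity, while $d(\zeta,i)\ge\varrho$ implies $\operatorname{Im}\zeta\le(1+|\zeta|^2)e^{-\varrho}$. Both bounds then follow by direct integration.

Call the left endpoints of the $B$ parts of $I_i$ its \emph{grid points}. Let $Z$ be the set of tuples $a=(a_i)$ of grid points whose box contains a solution. Let $\mathcal E\subset\mathcal B^*$ be spanned by the values of $V$ at the endpoints of the $I_i$, so that $\dim\mathcal E\le4m$. Divide \eqref{3.7} by $\sigma'$ and use the second bound in \eqref{4.1}. For each $a\in Z$ we obtain numbers $c_i(a)$ with $1\le|c_i(a)|\le2$ such that
\begin{equation}\label{4.2}
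S_a=\sum_ic_i(a)D_{I_i}(a_i)\quad\text{satisfies}\quad\dist(S_a,\mathcal E)\le C_*R^2/B .
\end{equation}

Put $h_i=R^6|I_i|/B$ and $\Gamma_{ij}=\{\gamma:d(o_{I_i},\gamma o_{I_j})\le R/2\}$. By \eqref{1.2}, $|\Gamma_{ij}|\le R^2$. For grid points $x\in I_i$ and $y\in I_j$, we make two definitions.
\begin{itemize}
\item $(j,y)$ \emph{masks} $(i,x)$ if $|\gamma y-x|\le4h_i$ for some $\gamma\in\Gamma_{ij}$.
\item $(i,x)$ is \emph{exceptional} if $|\gamma w-x|\le4h_i$ for some $j$, some $\gamma\in\Gamma_{ij}$ and some $w\in\partial I_j\cup\{\infty\}$, or if $|\gamma x-x|\le4h_i$ for some $\gamma\in\Gamma_{ii}\setminus\{1\}$.
\end{itemize}
There is a $W=O(R^9)$ such that each $(j,y)$ masks at most $W$ grid points of $I_i$, and at most $W$ grid points of $I_i$ are exceptional. Only the condition $|\gamma x-x|\le4h_i$ needs comment. By \eqref{1.2}, the translation length of $\gamma$ is at least $1/R$. If $x_\pm$ are the fixed points of $\gamma$, this length equals
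$$\Bigl|\,\log\Bigl|\frac{\gamma x-x_+}{x-x_+}\Bigr|-\log\Bigl|\frac{\gamma x-x_-}{x-x_-}\Bigr|\,\Bigr|,$$
where a term is omitted if its fixed point is $\infty$. So $x$ lies within $O(Rh_i)$ of a fixed point, which leaves $O(R^7)$ grid points for each $\gamma$.

\begin{lemma}\label{rank}
Let $H=4m+1$. There do not exist $a^1,\dots,a^H\in Z$ and indices $i_1,\dots,i_H$ such that, for each $p$, the pair $(i_p,a^p_{i_p})$ is not exceptional and is not masked by any $(j,a^{p'}_j)$ with $(p',j)\ne(p,i_p)$.
\end{lemma}

\begin{proof}
Suppose that they exist. For each $p$ we construct a deformation that detects $S_{a^p}$ and none of the other $S_{a^{p'}}$. Write $i=i_p$, $x=a_i^p$ and $h=h_i$. Let $\phi$ be a real radial bump function on $\mathbb C$, equal to one for $|\zeta|\le1$ and to zero for $|\zeta|\ge2$. Put
$$\mu_0=\bar\partial\bigl(h\phi((\zeta-x)/h)\bigr),\qquad\mu_1=\mu_0\mathbf 1_{\{\operatorname{Im}\zeta\ge he^{-R/5}\}},\qquad
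\mu^p=\sum_{\gamma\in\Gamma}(\mu_1\circ\gamma)\,\overline{\gamma'}/\gamma' .$$
Then $\mu_1$ is bounded, and it is supported within distance $R/5+R/100+O(1)\le R/4$ of $o_{I_i}$. By \eqref{1.2}, $\mu^p\in\mathcal B$ has norm $O(R^2)$.

Let $y=a_j^{p'}$ and $q=q_{I_j,y}$. Define $q^\gamma$ by $q^\gamma(\gamma\zeta)\gamma'(\zeta)^2=q(\zeta)$. This is a real rational function with the same $L^1$-norm as $q$, whose poles lie in $\gamma(\{y,\infty\}\cup\partial I_j)$. A change of variables gives
$$D_{I_j}(y)[\mu^p]=-\frac2\pi\sum_\gamma\operatorname{Re}\iint_\HH\mu_1\,q^\gamma\,dA .$$
If $\gamma\notin\Gamma_{ij}$, then $\gamma^{-1}(\operatorname{supp}\mu_1)$ is at distance at least $R/4$ from $o_{I_j}$. These sets overlap at most $R^2$ times, so by \eqref{4.1} such $\gamma$ contribute $O(R^2e^{-R/8})$ in all.

Let $\gamma\in\Gamma_{ij}$. By hypothesis $q^\gamma$ has no pole in the disc $|\zeta-x|\le4h$, unless $(p',j,\gamma)=(p,i,1)$. In that case its only pole in the disc is $x$, with residue $1/|I_i|$. In either case the mean value property gives $|q^\gamma|=O(h^{-2})$ on the annulus $h\le|\zeta-x|\le2h$ that supports $\mu_0$. So replacing $\mu_1$ by $\mu_0$ costs $O(e^{-R/5})$. By reflection and the Cauchy--Pompeiu formula,
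$$-\frac2\pi\operatorname{Re}\iint_\HH\mu_0\,q^\gamma\,dA=-\frac1\pi\iint_{\mathbb C}\mu_0\,q^\gamma\,dA$$
equals $h/|I_i|=R^6/B$ if $(p',j,\gamma)=(p,i,1)$, and vanishes otherwise.

Let $\tilde S_{p'}$ be an element of $\mathcal E$ nearest to $S_{a^{p'}}$. Summing over $j$ and using \eqref{4.2}, we get
$$\tilde S_{p'}[\mu^p]=\delta_{pp'}\,c_{i_p}(a^p)\,R^6/B+O(R^4/B).$$
Since $H\le2R+1$, this $H\times H$ matrix is strictly diagonally dominant, and hence invertible. That contradicts $\dim\mathcal E\le4m$.
\end{proof}

\begin{proof}[End of proof of Lemma~\ref{relations}]
We may assume that $Z$ is not empty. We pass to a well spread subset of $Z$, as in proofs of the sunflower lemma (see \cite{ALWZ}). Let $Y=9m^2H^2W$. Choose a maximal set $\mathcal S$ of indices for which one can fix the coordinates in $\mathcal S$ so that the corresponding fiber $Z'$ of $Z$ has $|Z'|\ge Y^{-|\mathcal S|}|Z|$. By maximality, a coordinate outside $\mathcal S$ takes any given value on less than a fraction $1/Y$ of $Z'$.

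Call $a\in Z'$ \emph{free} if there is an $i\notin\mathcal S$ such that $(i,a_i)$ is not exceptional and is not masked by any $(j,a_j)$ with $j\ne i$. Suppose that at least half of $Z'$ is free. Pick $H$ free elements $a^p$ independently and uniformly at random. For $p\ne p'$, $i\notin\mathcal S$ and any $j$, the probability that $(j,a_j^{p'})$ masks $(i,a_i^p)$ is at most $2W/Y$. Since $8m^2H^2W/Y<1$, there is a choice for which this never happens. This contradicts Lemma~\ref{rank}.

So at least half of $Z'$ is not free. If $a$ is not free, then for each $i\notin\mathcal S$ either $(i,a_i)$ is exceptional, or it is masked by $(j,a_j)$ for some $j=j(i)\ne i$. There are at most $(2m)^{2m}$ patterns of these alternatives. Fix one. The cycles of the partial map $i\mapsto j(i)$ are disjoint and have length at least two, so there are at most $m$ of them. Choose the value of one coordinate in each cycle, in at most $B^m$ ways. The remaining coordinates outside $\mathcal S$ can then be chosen one after another, each in at most $W$ ways. Therefore
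$$|Z|\le Y^{2m}|Z'|\le2\,(2mWY)^{2m}B^m\le(R^{C_*}B)^m .$$
This proves the single step, and hence the lemma. The proof of \eqref{1.3} is now complete.
\end{proof}

\section{Sup-norm estimates}

To prove \eqref{1.4} we keep the notation of \S2. Let $K=C_*\eps^{-2}$ and $L=\frac K3\log\la$, and take
$$\Theta(u)=2L^{-1}(\psi*\psi)(u/L)\cos\la u,\qquad\hat\Theta(s)=\rho^2(L(s-\la))+\rho^2(L(s+\la)).$$
Then $\hat\Theta$ is nonnegative on $\R$, is negligible at the eigenvalues below $1/4$, and is $1+o(1)$ at the frequency of $e$. So, with $\mathsf k$ as in \eqref{2.3},
\begin{equation}\label{5.1}
(1+o(1))|e(z)|^2\le\mathsf k(0)+\sum_{\gamma\ne1}\mathsf k(d(z,\gamma_\om z))+O(1),\qquad\mathsf k(0)\le C_*\la/L .
\end{equation}

Use a smooth partition of unity to split $\Theta$ into a piece where $|u|\le\frac18\log\la+2$ and $O(\log\la)$ pieces where $|u|=T+O(1)$, with $\frac18\log\la\le T\le K\log\la$. The first piece contributes $O(\la^{1/8})$ terms to the sum in \eqref{5.1}, each of size $O(\la^{1/2})$. By \eqref{2.4}, each other piece contributes, up to a negligible error, the real part of a sum
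$$S(\om)=\la^{\frac12}e^{-T/2}\sum_\gamma a(d_\gamma(\om))\,e^{i\la d_\gamma(\om)}$$
over a $(T,1)$-family. Apply Proposition~\ref{mean} to $S^{24}$, with $\delta=\frac18$. The mean of $|S|^{48}$ over $\Omega_0$ is $O(\la^{27})$, so $|S|\le\la^{3/4}$ off a fraction $O(\la^{-9})$ of $\Omega_0$.

Let $z$ run through a $\la^{-2}$-net of $\mathcal F$ with $O(\la^4)$ points. By the Borel--Cantelli lemma, for almost every $\om$ and all large $\la$, the sum in \eqref{5.1} is $O(\la^{3/4}\log\la)$ at every point of the net. Since $\|\nabla e\|_\infty\le C\la^{3/2}$, we conclude that
$$\|e\|_{L^\infty}^2\le\frac{C_*\la}{K\log\la}$$
for large $\la$, with a constant independent of $K$. This is \eqref{1.4} if the constant in the definition of $K$ is large enough, and Theorem~\ref{main} is proved. \qed

As \eqref{1.4} holds for every unit vector of an eigenspace, it also shows that the multiplicity of a large $\la$ is at most $\eps^2|M|\la/\log\la$.

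\section{Remarks on the size of $\eps$}

The proof uses the equation \eqref{1.1} only through the wave group for times at most $K\log\la$. For every $c>0$ there are quasimodes of width $c/\log\la$ that keep a positive share of their mass on a closed geodesic \cite{Br,EN}. One should therefore not expect a bounded $K$ to give $o(1)$ in \eqref{1.3}.

On the other hand, Proposition~\ref{moment} fails on a fixed surface once $\kappa$ is small enough. By \eqref{2.1}, the $\approx e^T$ vectors $\nabla d_\gamma$ with $d_\gamma=T+O(1)$ lie in a ball of radius $O(T)$ in $\R^{6g-6}$. At precision $e^{-\kappa T}$, the number of coinciding pairs is thus at least $ce^{2T}(Te^{\kappa T})^{-(6g-6)}$. So our method cannot make $K$ unbounded on a fixed surface.

We also do not obtain a power gain for $\|e_\la\|_{L^6}$. The localized estimate of \cite{S16} requires control of all balls, whereas \eqref{1.7} leaves out a small part of the mass.

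Two problems suggest themselves. The first is whether, on almost every surface of a given genus, \eqref{1.3} holds for every $\eps>0$. The second is whether $r\la^{8\delta}$ in \eqref{2.11} can be replaced by $r^{1+c}$ for some $c>0$. Square-root cancellation in \eqref{2.8} stops exactly at the exponent one. Passing it appears to be the main step from the upper bounds \eqref{1.7} towards equidistribution on most balls of polynomially small radius.

\end{document}
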